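# Maximum likelihood for Matérn fields observed at arbitrary sites

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Matérn Gaussian field is observed at $n$ distinct points of a bounded subset of $\mathbb R^d$, and all three covariance parameters are estimated by maximum likelihood. We prove that the smoothness estimator is $\sqrt n$-consistent, with sub-Gaussian tails, uniformly over all configurations of sites. The range estimator attains the optimal rate for every configuration. If the smallest distance between sites is $e^{-o(\sqrt n)}$, we obtain asymptotic normality, efficiency and validity of plug-in kriging. For normality, this separation condition is sharp. We also determine when two Matérn laws are equivalent on an arbitrary bounded set. The proofs rest on Schatten-class estimates for Sobolev embeddings restricted to a finite set.

## 1. Introduction

Let $Y$ be a centred Gaussian field on $\mathbb R^d$ with covariance $\int e^{i\xi\cdot(x-x')}f_\theta(\xi)\,d\xi$, where
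$$f_\theta(\xi)=e^b(\kappa+|\xi|^2)^{-s},\qquad s=\nu+d/2,$$
$$\theta=(b,\nu,\kappa)\in\Theta=\mathbb R\times[\nu_-,\nu_+]\times[\kappa_-,\kappa_+].$$
Here $0<\nu_-<\nu_+$ and $0<\kappa_-<\kappa_+$. The smoothness is $\nu$, the range is $\kappa^{-1/2}$, and $e^b$ is the microergodic amplitude.

A *design* is a finite set $X\subset\mathbb R^d$ of diameter at most $1$. Any bounded region reduces to this case by rescaling. We observe $Y$ on $X$ without noise, under a true parameter $\theta_0\in\Theta$. Let $n=|X|$, and let $\hat\theta$ be any measurable maximiser of the likelihood over $\Theta$.

### Previous results

For known $\nu$ and $d\le3$, the amplitude estimator is consistent and asymptotically normal [22, 21, 8]. The case of unknown $\nu$ goes back to Stein [20, §6.7] and is listed as open in [15, §3.1.2]. The best results so far are the following.

- Petit [13] proves joint normality of $(\hat b,\hat\nu)$, and optimality of plug-in prediction, for equispaced points on the circle.
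- Simas and Wallin [19] prove local asymptotic normality and joint normality of $(\hat b,\hat\nu)$ on regular cubic grids in $\mathbb R^d$, with the range held fixed.
- Korte-Stapff, Karvonen and Moulines [9] prove consistency of $\hat\nu$ for quasi-uniform sites on closed manifolds, with the other parameters fixed. They write that "any sequence of sampling sites should suffice", and that refined techniques are needed to show this.
- Estimators other than maximum likelihood are given by Loh, Sun and Wen [11] for three sampling schemes, and by Castruccio [6] for gridded or continuous data.
- Qaqish et al. [17] prove joint normality, range included, for scattered observations with measurement error. That is a different experiment, with different rates. I rely on the account of it in [6].

Prediction with estimated parameters is a related long-standing problem; see [20, Preface] and [16].

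### New results

Order $X$ by the farthest-point rule. Choose $x_1$ arbitrarily and set $h_1=1$. For $j\ge2$, let $x_j$ maximise the distance to $\{x_1,\dots,x_{j-1}\}$, and call that distance $h_j$. Then $h_1\ge\dots\ge h_n$, and $h_n$ is the smallest distance between sites. Put
$$J=J(X)=\sum_{j=1}^n h_j^4 .$$

**Theorem 1 (all designs).** There are $n_0,c,C>0$, depending only on $d,\nu_\pm,\kappa_\pm$, such that for every design with $n\ge n_0$, every $\theta_0\in\Theta$ and every $z\ge0$,
$$\mathbb P\left\{n(\hat\nu-\nu_0)^2+J(\hat\kappa-\kappa_0)^2+\frac{\sqrt n\,|\hat b-b_0|}{1+\log(1/h_n)}>z\right\}\le Ce^{-cz}.$$
If the designs are the initial segments of any sequence of distinct points, then $\hat\nu\to\nu_0$ almost surely and $\hat b\to b_0$ in probability.

The rate $J^{-1/2}$ is minimax for every design (§4). For quasi-uniform sites in a cube, $J$ has order $1$, $\log n$ or $n^{1-4/d}$ according as $d\le3$, $d=4$ or $d\ge5$. The other two rates are exact on grids [19].

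**Theorem 2 (limit law).** Let $\nu_0\in(\nu_-,\nu_+)$, and let $X_n$ be designs of size $n\to\infty$ with
$$\log(1/h_n)=o(\sqrt n).\tag{1}$$
Assume one of the following.

- **(A)** $\sum_jh_j^p$ is bounded in $n$ for some $p\in(2,4)$. This is automatic if $d\le3$. Put $\vartheta=(b,\nu)$.
- **(B)** $J\to\infty$ and $\kappa_0\in(\kappa_-,\kappa_+)$. The first condition is automatic if $d\ge4$ and the sites become dense in a ball. Put $\vartheta=(b,\nu,\kappa)$.

Let $\mathcal I_n$ be the Fisher information for $\vartheta$ at $\theta_0$. Then the model is locally asymptotically normal in $\vartheta$, and
$$\mathcal I_n^{1/2}(\hat\vartheta-\vartheta_0)\Rightarrow\mathcal N(0,I).$$
Twice the log-likelihood ratio for the hypothesis $\nu=\nu_0$ converges in law to $\chi^2_1$. Normality can fail if $o(\sqrt n)$ in (1) is replaced by $O(\sqrt n)$.

In case (A) the range is still estimated, yet $(\hat b,\hat\nu)$ is as efficient as if the range were known. Condition (1) holds almost surely for i.i.d. sites with a bounded density.

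**Theorem 3 (plug-in kriging).** In the setting of Theorem 2, let $x_n^*\notin X_n$ be such that the sets $X_n\cup\{x_n^*\}$ are designs satisfying (1). In case (A), assume also that they lie in a compact set $E$ with $\sup_{x\in E}\operatorname{dist}(x,X_n)\to0$. Let $m_\theta$ and $\sigma_\theta^2$ be the conditional mean and variance of $Y(x_n^*)$ given the data, computed under $\theta$. Then, in probability,
$$(m_{\hat\theta}-m_{\theta_0})/\sigma_{\theta_0}\to0,\qquad \sigma_{\hat\theta}/\sigma_{\theta_0}\to1 .$$
In particular, plug-in prediction intervals have asymptotically exact coverage.

**Theorem 4 (equivalence).** Let $E\subset\mathbb R^d$ be bounded and infinite, with covering numbers $N(E,h)$. The laws of $Y|_E$ under $\theta\ne\theta'$ are equivalent if and only if
$$b=b',\qquad \nu=\nu',\qquad \int_0^1N(E,h)\,h^3\,dh<\infty .$$
Otherwise they are singular.

For domains, this recovers the theorems of Zhang [22] ($d\le3$), Pillai [14] ($d=4$) and Anderes [1] ($d\ge5$); see also [4, 6].

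### Method

Kovács, Lang and Petersson [10] bound Schatten norms of covariance operators by working in the reproducing kernel Hilbert space and factoring through embeddings of Sobolev spaces. We apply this idea to the operator that compares two Matérn covariances on $X$. Lemma 5 shows that the singular values of the restricted embeddings are governed by the numbers $h_j$. The only geometric input is a volume inequality, which every design satisfies.

The two halves of Lemma 5 adapt Bernstein inequalities for kernels [12] and piecewise polynomial approximation [3]. Farthest-point orderings are used for kernel matrices in [18]. The likelihood argument follows the scheme of [7], and our non-diagonal normalisation appears for grids in [20, 5].

## 2. Sobolev embeddings on a finite set

In §§2–4, constants depend only on $d,\nu_\pm,\kappa_\pm$, and $n\ge n_0$ with $n_0$ large. We write $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for the operator norm.

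The points $x_1,\dots,x_j$ are $h_j$-separated, and every site is within $h_j$ of one of them. For $i\le j$, the $j$ disjoint balls of radius $h_j/2$ about these points therefore lie in a union of $i$ balls of radius $3h_i/2$. Hence
$$h_j\le3(i/j)^{1/d}h_i\qquad(i\le j).\tag{2}$$
Taking $i=1$ shows that (A) holds when $d\le3$.

Let $V$ be the $n$-dimensional space of real signed measures on $X$. The variance of $Y(\mu)=\int Y\,d\mu$ is
$$K_\theta(\mu)=\int|\hat\mu|^2f_\theta .$$
We give $V$ the inner product $K_0=K_{\theta_0}$. For $\mu\ne0$ and a real function $\phi(\xi)$, put
$$E^\theta_\mu\phi=K_\theta(\mu)^{-1}\int\phi\,|\hat\mu|^2f_\theta .$$
Let $T_\theta[\phi]$ be the self-adjoint operator on $(V,K_\theta)$ with this Rayleigh quotient, and write $T=T_{\theta_0}$.

If $|\phi|\le\phi'$, then every Schatten norm of $T_\theta[\phi]$, including the operator norm, is at most that of $T_\theta[\phi']$. To see this, compare diagonal entries in an eigenbasis of $T_\theta[\phi]$.

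Set
$$w=\kappa_0+|\xi|^2,\qquad L=\log w,\qquad \ell_j=\log h_j^{-2},\qquad \delta=\nu_-/2 .$$
Let $W_j\subset V$ consist of the measures supported on $\{x_1,\dots,x_j\}$.

**Lemma 5.** There are a constant $D\in\mathbb N$ and subspaces $U_j\subset V$ of codimension at most $Dj$ such that, for all $\theta\in\Theta$,
$$E_\mu^\theta(h_j^2w)^\delta\lesssim1\quad(\mu\in W_j),\qquad E_\mu^\theta(h_j^2w)^{-1}\lesssim1\quad(\mu\in U_j).$$

*Proof.* We have $f_\theta\asymp e^bw^{-s}$ uniformly on $\Theta$. Dilate the sites by $1/h_j$. In the new frequency variable, $h_j^2w$ becomes $\omega=h_j^2\kappa_0+|\xi|^2$. It satisfies $|\xi|^2\le\omega\lesssim1+|\xi|^2$, and $2\omega\ge1+|\xi|^2$ wherever $\omega\ge1$.

Fix an integer $k\ge\nu_++d/2+1$. Then $\int|\hat\mu|^2\omega^{-s}\gtrsim\|\mu\|_{H^{-k}}^2$. Since $\omega^\delta\le1$ on $\{\omega\le1\}$ and $\omega^{-1}\le1$ on $\{\omega\ge1\}$, it suffices to prove
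$$\|\mu\|_{H^{-d/2-\delta}}\lesssim\|\mu\|_{H^{-k}}\ \text{ on }W_j,\qquad \int|\hat\mu|^2|\xi|^{-2k}\lesssim\|\mu\|^2_{H^{-k}}\ \text{ on }U_j .$$

Let $\mu=\sum_{i\le j}c_i\delta_{x_i}$. The points are now $1$-separated. The Fourier transform of $(1+|\xi|^2)^{-d/2-\delta}$ is bounded and decays exponentially, so Schur's test gives $\|\mu\|^2_{H^{-d/2-\delta}}\lesssim\sum c_i^2$. Testing $\mu$ against a sum of disjoint bumps of heights $c_i$ gives $\sum c_i^2\lesssim\|\mu\|_{H^{-k}}^2$. This proves the first inequality.

For the second, take a smooth $\chi$ that equals $1$ on the closed unit ball and is supported in $B(0,2)$. For $i\le j$, put
$$\chi_i=\chi(\cdot-x_i)\prod_{i'<i}\bigl(1-\chi(\cdot-x_{i'})\bigr).$$
Then $\sum\chi_i=1$ on $X$. The balls $B_i=B(x_i,2)$ have bounded overlap, so the $\chi_i$ are uniformly bounded in $C^k$.

Let $U_j$ consist of the $\mu$ with $\mu(\chi_iP)=0$ for all $i\le j$ and all polynomials $P$ of degree less than $k$. Let $D$ be the dimension of this space of polynomials. For a Schwartz function $\varphi$, Poincaré's inequality gives such polynomials $P_i$ with $\|\varphi-P_i\|_{H^k(B_i)}\lesssim\|\nabla^k\varphi\|_{L^2(B_i)}$. For $\mu\in U_j$,
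$$|\mu(\varphi)|=\Bigl|\mu\Bigl(\sum_i\chi_i(\varphi-P_i)\Bigr)\Bigr|\lesssim\|\mu\|_{H^{-k}}\|\nabla^k\varphi\|_{L^2}.$$
Duality gives the second inequality. ∎

Jensen's inequality and $x_+\le e^x$ now give a constant $C_0$ such that
$$\begin{aligned}
E^\theta_\mu L&\le\ell_j+C_0, & E^\theta_\mu w^{-1}&\gtrsim h_j^2 &&(\mu\in W_j),\\
E^\theta_\mu(\ell_j-L)_+&\le C_0, & E^\theta_\mu w^{-1}&\lesssim h_j^2&&(\mu\in U_j).
\end{aligned}\tag{3}$$
Define
$$m=\lfloor n/(2D)\rfloor,\qquad \ell=\ell_m,\qquad g=L-\ell,\qquad S=n+\sum_{j\le m}(\ell-\ell_j)^2,$$
and write $g_-=\max(-g,0)$.

By (3) and the min–max principle, for $i>Dj$ the $i$th largest eigenvalues of $T_\theta[w^{-1}]$ and $T_\theta[g_-]$ are at most $Ch_j^2$ and $(\ell-\ell_j)_++C_0$, respectively. For the first $D$ eigenvalues, use $w^{-1}\lesssim1=h_1^2$ and $g_-\le\ell-\ell_1+C$. Thus, uniformly in $\theta$,
$$\|T_\theta[w^{-1}]\|_{p/2}^{p/2}\lesssim\sum_jh_j^{p}\quad(2\le p\le4),\qquad \|T_\theta[g_-]\|_2^2\lesssim S.\tag{4}$$

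## 3. Hellinger neighbourhoods

Let $A,B$ be positive definite forms on $V$. Let $\tau_1\le\dots\le\tau_n$ be the logarithms of the eigenvalues of $B$ relative to $A$. Put
$$\varrho(A,B)^2=\sum\tau_i^2,\qquad H(A,B)=\tfrac12\sum\log\cosh(\tau_i/2)\asymp\sum\min(\tau_i^2,|\tau_i|).$$
The Hellinger affinity of the two centred Gaussian laws is $e^{-H(A,B)}$. Clearly $H\le\varrho^2$. If $z\ge1$ and $H\le z$, then $\varrho\lesssim z$.

We use two facts from [2, §6.1]: $\varrho$ is the geodesic distance for the line element $\|A^{-1/2}\,dA\,A^{-1/2}\|_2$, and $\varrho(A,B)\ge\|\log A-\log B\|_2$. We also need
$$H(A,B')\lesssim H(A,B)+\varrho(B,B')^2,\tag{5}$$
$$\varrho(A,B)^2+\varrho(B,B')^2\le\varrho(A,B')^2\quad\text{if }A\le B\le B',\tag{6}$$
$$\varrho(A+R,B+R)\le\varrho(A,B)\quad\text{if }A\le B,\ R\ge0.\tag{7}$$
For (5), take $A=I$ and apply the Hoffman–Wielandt inequality to the logarithms. For (6), take $B=I$, so that $\operatorname{tr}(\log A\,\log B')\le0$. For (7), apply min–max to $1\le(B+R)(\mu)/(A+R)(\mu)\le B(\mu)/A(\mu)$.

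Write $H(\theta)=H(K_0,K_\theta)$ and use the coordinates
$$t=\nu_0-\nu,\qquad r=\kappa_0-\kappa,\qquad a=b-b_0+t\ell .$$
The operator representing $K_\theta$ on $(V,K_0)$ is
$$M_\theta=T\bigl[e^{a+tg}(1-r/w)^{-s}\bigr].\tag{8}$$
Since $|\partial_\kappa\log f_\theta|\lesssim w^{-1}$, (4) shows that changing $a$ and $r$ at fixed $t$ moves $K_\theta$ by a distance
$$\varrho\lesssim\sqrt n\,|\Delta a|+\sqrt J\,|\Delta r|.\tag{9}$$

**Proposition 6.** If $z\ge1$ and $H(\theta)\le z$, then
$$nt^2+Jr^2\lesssim z,\qquad na^2+St^2\lesssim z^2 .$$

*Proof.* Let $\Phi(\mu)=\log(K_\theta(\mu)/K_0(\mu))$. Integrate its derivative, moving first $(b,\nu)$ and then $\kappa$. This gives
$$\Phi(\mu)=a+t(\alpha(\mu)-\ell)+r\beta(\mu).\tag{10}$$
Here $\alpha(\mu)$ is an average of values $E^{\theta'}_\mu L$, and $\beta(\mu)>0$ is comparable to an average of values $E^{\theta'}_\mu w^{-1}$, with $\theta'\in\Theta$. So (3) bounds both.

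*Step 1: the range.* We eliminate $a$ and $t$ from (10) by comparing three scales. Put $N=2D+2$ and $k_*=\lfloor\log_Nn\rfloor$. For $0\le k\le k_*$, put
$$\lambda_k=\ell_{N^k},\qquad y_k=N^ke^{-2\lambda_k}.$$
Then $J\lesssim\sum y_k$, $y_k\le N^k$ and $y_{k+1}\le Ny_k$. By (2), there is $c_1>0$ with
$$\lambda_k-\lambda_i\ge c_1(k-i)-2\log3\qquad(k\ge i).\tag{11}$$

Let $V^\circ$ be spanned by the eigenvectors of $M_\theta$ with $|\tau_i|\le1$. Its codimension is at most $C_1z$, and $\|(M_\theta-I)|_{V^\circ}\|_2^2\lesssim z$. Let $k_0\ge1$ be least with $N^{k_0}\ge4C_1z$. The spaces
$$V_k=W_{N^k}\cap W_{N^{k-1}}^\perp\cap U_{N^{k-1}}\cap V^\circ\qquad(k_0\le k\le k_*)$$
are mutually orthogonal, and
$$\dim V_k\ge N^k-(D+1)N^{k-1}-C_1z\ge N^k/4.$$

For unit $\mu\in V^\circ$ we have $|\Phi(\mu)|\lesssim|\langle(M_\theta-I)\mu,\mu\rangle|$. From an orthonormal basis of each $V_k$, choose the vector $\mu_k$ with least $|\Phi|$. Write $\Phi_k,\alpha_k,\beta_k$ for the values at $\mu_k$. Then
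$$\sum_kN^k\Phi_k^2\lesssim z,\qquad \lambda_{k-1}-C_0\le\alpha_k\le\lambda_k+C_0,\qquad e^{-\lambda_k}\lesssim\beta_k\lesssim e^{-\lambda_{k-1}}.\tag{12}$$

Let $q$ be a large integer. Call $k\in[k_0+q,k_*-q]$ *regular* if
$$\lambda_k-\lambda_{k-q-1}\le(q+1)\log N.$$
For regular $k$, (11) and (12) give, with constants independent of $q$,
$$\alpha_{k+q}-\alpha_k\ge1,\qquad 1\le\alpha_k-\alpha_{k-q}\le Cq,\qquad \beta_{k-q}\ge ce^{c_1q}\beta_k .$$
Thus $\alpha_k=\eta\alpha_{k-q}+(1-\eta)\alpha_{k+q}$ for some $\eta\in[(1+Cq)^{-1},1]$. Fix $q$ so large that $ce^{c_1q}\ge2(1+Cq)$. By (10),
$$\eta\Phi_{k-q}+(1-\eta)\Phi_{k+q}-\Phi_k=r\bigl(\eta\beta_{k-q}+(1-\eta)\beta_{k+q}-\beta_k\bigr).$$
The bracket on the right is at least $\beta_k$. Now (12) gives $r^2\sum_{k\text{ regular}}y_k\lesssim z$.

If $k\in[k_0+q,k_*-q]$ is not regular, then
$$y_k\le N^{-q-1}y_{k-q-1}\le\tfrac12y_{k-q-1}.$$
The indices $k<k_0+q$ contribute at most $Cz$ to $\sum y_k$. Since $r$ is bounded, absorbing the non-regular terms gives $r^2\sum_{k\le k_*-q}y_k\lesssim z$. The last $q$ terms $y_k$ are each $\lesssim y_{k_*-q}$. Hence $Jr^2\lesssim z$.

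*Step 2: smoothness and amplitude.* By Step 1, (9) and (5), setting $r=0$ keeps $H\lesssim z$. So assume $r=0$. Assume also $t\ge0$; otherwise apply the argument to $-\Phi$ and the numbers $-\tau_i$.

Min–max on $W_j$ gives
$$\tau_j\le a+t(\ell_j-\ell+C_0).\tag{13}$$
By (2), $\ell_j\le\ell-2C_0-1$ for all $j\le cn$, if $c$ is small. So at least $\lfloor cn\rfloor$ of the $\tau_i$ are at most $a-(C_0+1)t$. Since $\dim U_m\ge n/2$, at least $n/2$ of them are at least $a-C_0t$.

As $\sum\min(\tau_i^2,|\tau_i|)\lesssim z$, we obtain
$$a-C_0t\le\varepsilon,\qquad (C_0+1)t-a\le\varepsilon,\qquad\text{where }\varepsilon=C\bigl(\sqrt{z/n}+z/n\bigr).$$
Therefore $t+|a|\lesssim\varepsilon$. This gives $na^2\lesssim z^2$ and, because $t$ is bounded, $nt^2\lesssim z$.

Finally, (13) gives $t(\ell-\ell_j)\le|\tau_j|+|a|+C_0t$. Square, sum over $j\le m$, and use $\sum\tau_j^2\lesssim z^2$. ∎

For clustered sites, derivatives in $\nu$ can be arbitrarily large. The next lemma uses monotonicity in their place.

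**Lemma 7.** For $z\ge1$ and $0<\varepsilon\le1$, the set $\{K_\theta:H(\theta)\le z\}$ can be covered by $C(z/\varepsilon)^4$ balls of $\varrho$-radius $\varepsilon$.

*Proof.* By Proposition 6 and (9), rounding $a$ and $r$ to $O(z/\varepsilon)$ values each costs distance $O(\varepsilon)$. Fix a rounded value of $r$, with corresponding $\kappa$. Multiplying all forms by $e^a$ is an isometry, so we may take $a=0$.

Let $t_1$ be the largest or the smallest value of $t$ on the compact set $\{H\le z\}$. It remains to cut the curve with coordinates $(a,t,r)=(0,xt_1,r)$, $0\le x\le1$, into $O(z^2/\varepsilon^2)$ pieces of diameter $O(\varepsilon)$. Put
$$K[\phi](\mu)=\int e^{\phi}|\hat\mu|^2f_{(b_0,\nu_0,\kappa)},\qquad \tilde g=\log(\kappa+|\xi|^2)-\ell,\qquad \gamma=t_1\tilde g .$$
The curve is $K[x\gamma]$. By Proposition 6 and (9), $\varrho(K[0],K[\gamma])\lesssim z$. Since $\tilde g-g$ is bounded, (4) also holds for $\tilde g_-$.

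Let $G=K[-\gamma_-]$. Let $K_{\theta'}$ denote $K[0]$ if $t_1\ge0$, and $K[\gamma]$ if $t_1<0$. In both cases, Jensen's inequality gives
$$1\ge\frac{G(\mu)}{K_{\theta'}(\mu)}=E^{\theta'}_\mu e^{-|t_1|\tilde g_-}\ge\exp\bigl(-|t_1|E^{\theta'}_\mu\tilde g_-\bigr).$$
By min–max, (4) and Proposition 6, $\varrho(G,K_{\theta'})\lesssim|t_1|\sqrt S\lesssim z$. So $G$ is within $Cz$ of both endpoints of the curve.

The curve $A(x)=K[x\gamma_+-\gamma_-]$ increases from $G$ to $K[\gamma]$. The curve $B(x)=K[-x\gamma_-]$ decreases from $K[0]$ to $G$. Cut each at successive distances $\varepsilon$. By (6), this divides $[0,1]$ into $O(z^2/\varepsilon^2)$ intervals on which both curves have diameter at most $\varepsilon$.

Since $\gamma_+\gamma_-=0$, we have
$$K[x\gamma]=A(x)+B(x)-G,\qquad A(x)\ge G,\quad B(x)\ge G .$$
Two applications of (7) show that $K[x\gamma]$ has diameter at most $2\varepsilon$ on each interval. ∎

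## 4. Proofs of Theorems 1 and 4

**Proof of Theorem 1.** Let $Z(\theta)$ be the likelihood ratio against $\theta_0$. Then $\mathbb EZ(\theta)^{1/2}=e^{-H(\theta)}$. We also have
$$\|Z(\theta)^{1/8}-Z(\theta')^{1/8}\|_{L^8}\lesssim\varrho(K_\theta,K_{\theta'}).\tag{14}$$
Indeed, along a unit-speed geodesic of covariance forms, the derivative of $Z^{1/8}$ is $\frac18Z^{1/8}$ times the score. Its $L^8$ norm under $\theta_0$ is $\frac18$ of the $L^8$ norm of the score under the current law. Under that law the score is a centred Gaussian quadratic form of variance $\frac12$, so this norm is bounded.

For $z\ge1$, consider the shell $\{z\le H\le2z\}$. By Lemma 7 it contains nets of mesh $\varepsilon_k=2^{-k}\varepsilon$ and size $O((z/\varepsilon_k)^4)$. Link each net point to a nearest point of the preceding net. By (14), the supremum of $Z^{1/8}$ over the shell exceeds its maximum over the first net by a random variable of $L^8$ norm
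$$\lesssim\sum_{k\ge0}(z/\varepsilon_k)^{1/2}\varepsilon_k\lesssim(z\varepsilon)^{1/2}.$$
By Markov's inequality, the probability that $Z\ge1$ somewhere on the shell is $\lesssim(z/\varepsilon)^4e^{-z}+(z\varepsilon)^4$. Take $\varepsilon=e^{-z/8}$ and sum over dyadic shells:
$$\mathbb P\{Z(\theta)\ge1\text{ for some }\theta\text{ with }H(\theta)\ge z\}\lesssim e^{-z/3}.\tag{15}$$

Since $Z(\hat\theta)\ge1$, Proposition 6 applies to $\hat\theta$ outside this event. It bounds the errors of $\hat\nu$ and $\hat\kappa$ as required, and gives
$$|\hat b-b_0|\le|\hat a|+\ell|\hat t|\lesssim z\bigl(n^{-1/2}+\ell S^{-1/2}\bigr).\tag{16}$$
As $S\ge n$ and $\ell\le2\log(1/h_n)$, the tail bound follows. The Borel–Cantelli lemma gives $\hat\nu\to\nu_0$ almost surely.

Now take initial segments of a fixed sequence, and fix $j\ge2$. The design is covered by $j-1$ balls of radius $h_j$, so two of the first $j$ terms of the sequence share a ball. Thus $\ell_j$ stays bounded as $n\to\infty$, while $\ell\to\infty$ by (2). Hence $S/\ell^2\to\infty$, and (16) gives consistency of $\hat b$. ∎

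By (9), two parameters differing only in $\kappa$, by $(\kappa_+-\kappa_-)J^{-1/2}$, have affinity bounded below. Le Cam's two-point bound shows that no estimator improves on the rate $J^{-1/2}$.

**Proof of Theorem 4.** Rescale so that $\operatorname{diam}E\le1$, and take $\theta_0=\theta'$. The affinity of the laws on $E$ is the infimum of the affinities on finite sets $X\subset E$. By the Feldman–Hájek dichotomy, the laws are equivalent if $\sup_XH(\theta)<\infty$, and singular otherwise. By Proposition 6 and (9), this supremum is finite exactly when $\nu=\nu'$, $b=b'$ and $\sup_XJ(X)<\infty$.

Let $\mathsf P(X,h)$ be the largest size of a subset of $X$ with all distances greater than $h$. For $h<1$,
$$\mathsf P(X,2h)\le\#\{j:h_j>h\}\le\mathsf P(X,h),\qquad J=4\int_0^1\#\{j:h_j>h\}\,h^3\,dh .$$
Monotone convergence along a dense sequence in $E$ shows that $\sup_XJ(X)<\infty$ exactly when $\int_0^1\mathsf P(E,h)h^3dh<\infty$. Packing and covering numbers give the same condition. ∎

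The last display and Fatou's lemma also justify the remark in (B).

## 5. Proof of Theorem 2

From now on, constants may also depend on the bound in (A) and on the radius of the local parameter set. Put
$$\Lambda=1+\ell_n,\qquad \epsilon_n=\Lambda/\sqrt n\to0,\qquad \Gamma=\sqrt n+\|T[|g|]\|_2,$$
and use the local parameter
$$u=(\sqrt n\,a,\ \Gamma t,\ \sqrt J\,r).$$

**Step 1: expansion of the covariance.** Let $y=(L-\ell_n)_+$. Lemma 5 with $W_n=V$ gives $\|T[e^{\delta y}]\|\lesssim1$. Also $|g|\lesssim\Lambda+y$, so $\|T[|g|]\|\lesssim\Lambda$.

Suppose $|a|+|t|=O(n^{-1/2})$ and $n$ is large. On $\{y\le\Lambda\}$ we have $|g|\lesssim\Lambda$ and $|a+tg|\lesssim\epsilon_n$. On $\{y>\Lambda\}$ we have $|g|\lesssim y$, $|a+tg|\le\delta y/2$ and $w^{-1}\le h_n^2$. Checking the two regions separately gives
$$\begin{aligned}
e^{a+tg}&\lesssim e^{\delta y},\\
|g|e^{a+tg}&\lesssim|g|+e^{\delta y},\\
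|e^{a+tg}-1-a-tg|&\lesssim(a^2+t^2)e^{\delta y}+t^2\Lambda|g|,\\
w^{-1}|e^{a+tg}-1|&\lesssim\epsilon_n\bigl(w^{-1}+h_n^2e^{\delta y}\bigr).
\end{aligned}$$

The function $1-r/w$ is bounded above and away from zero. So $(1-r/w)^{-s}-1=O(|r|/w)$, and replacing $s$ by $s_0$ changes it by $O(|tr|/w)$. Put $B_r=T[(1-r/w)^{-s_0}-1]$. From (8), (4) and $nh_n^4\le J$, we get
$$\|M_\theta-I-aI-tT[g]-B_r\|_2\lesssim\epsilon_n|u|.\tag{17}$$
Differentiating (8) and using the same pointwise bounds gives
$$\begin{gathered}
\|\partial_aM_\theta\|_2\lesssim\sqrt n,\qquad\|\partial_tM_\theta\|_2\lesssim\Gamma,\qquad\|\partial_rM_\theta\|_2\lesssim\sqrt J,\\
\|\partial_aM_\theta\|+\|\partial_rM_\theta\|\lesssim1,\qquad\|\partial_tM_\theta\|\lesssim\Lambda .
\end{gathered}\tag{18}$$

**Step 2: localisation.** We claim that for each $z\ge1$ there is $R(z)$ such that, for large $n$,
$$H(\theta)\le z\ \Longrightarrow\ |u|\le R(z).\tag{19}$$
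Proposition 6 bounds $u_1$, $u_3$ and $\sqrt S|t|$. Let $M$ be the operator (8) at the coordinates $(0,t,0)$. By (9), $\|\log M\|_2=O(1)$. By (18), $\|M-I\|=o(1)$. Hence $\|M-I\|_2=O(1)$, and (17) gives
$$|t|\,\|T[g]\|_2\le O(1)+o(1)\Gamma|t| .$$
Since $|g|=g+2g_-$, (4) gives $\Gamma\le\|T[g]\|_2+C\sqrt S$. Therefore $\Gamma|t|=O(1)$, which proves (19).

By (15) and (19), $\hat u=O_{\mathbb P}(1)$. The same holds for the maximiser under the constraint $\nu=\nu_0$.

**Step 3: the information.** Put
$$A_1=I/\sqrt n,\qquad A_2=T[g]/\Gamma,\qquad A_3=s_0T[w^{-1}]/\sqrt J .$$
In case (A), let $v=(u_1,u_2)$ and $\Sigma_r=I+B_r$. In case (B), let $v=u$ and $\Sigma_r=I$; there $\|B_r-u_3A_3\|_2\lesssim u_3^2/\sqrt J$. Write $A(v)=\sum v_iA_i$. In both cases, uniformly for bounded $u$,
$$\|M_\theta-\Sigma_r-A(v)\|_2\to0,\qquad\|A(v)\|_2=O(1),\qquad\|A(v)\|\to0.\tag{20}$$

The Fisher information $F_n$ for $v$ satisfies $v^\top F_nv=\frac12\|A(v)\|_2^2$, so it is bounded. Its eigenvalues are also bounded away from zero. Otherwise, along a subsequence, there would be $v_n$ with $|v_n|=R(1)+1$ and $\|A(v_n)\|_2\to0$. The corresponding parameters, with $r=0$ in case (A), eventually lie in $\Theta$. By (20) they satisfy $H\to0$, contradicting (19).

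**Step 4: expansion of the likelihood.** Write $Y(\mu)=\langle\zeta,\mu\rangle$, with $\zeta$ standard Gaussian in $V$. Put $\chi(A)=\frac12(\langle A\zeta,\zeta\rangle-\operatorname{tr}A)$, so that $\|\chi(A)\|_{L^4}\lesssim\|A\|_2$. The log-likelihood ratio of a covariance $M$ is
$$\mathcal L(M)=\chi(I-M^{-1})+\tfrac12\bigl(\operatorname{tr}(I-M^{-1})-\log\det M\bigr).$$
Define $\Delta_n$ by $v^\top\Delta_n=\chi(A(v))$. We claim that, uniformly for bounded $u$,
$$\mathcal L(M_\theta)=\mathcal L(\Sigma_r)+v^\top\Delta_n-\tfrac12v^\top F_nv+o_{\mathbb P}(1).\tag{21}$$

First take a deterministic bounded sequence of values of $u$, and abbreviate $\Sigma=\Sigma_r$ and $A=A(v)$. The spectrum of $\Sigma$ lies in a fixed compact subset of $(0,\infty)$. In case (A), (4) shows that $\Sigma^{-1}-I$ and $\Sigma^{-1/2}-I$ are bounded in $\|\cdot\|_{p/2}$, hence in $\|\cdot\|_2$. In case (B) they vanish. Define $A'$, $Q$ and $Q'$ by
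$$M_\theta=\Sigma^{1/2}(I+A')\Sigma^{1/2},\qquad Q=I-(I+A')^{-1},\qquad Q'=\Sigma^{-1/2}Q\Sigma^{-1/2}.$$
We have $\|A(\Sigma^{-1/2}-I)\|_2\lesssim\|A\|\to0$. Together with (20), this shows that each of $A',Q,Q'$ differs from $A$ by $o(1)$ in $\|\cdot\|_2$. Direct calculation gives
$$\mathcal L(M_\theta)-\mathcal L(\Sigma)=\chi(Q')+\tfrac12\bigl(\operatorname{tr}Q-\log\det(I+A')\bigr)+\tfrac12\operatorname{tr}\bigl(Q(\Sigma^{-1}-I)\bigr).$$
The first term is $\chi(A)+o_{\mathbb P}(1)$. The second is $-\frac14\|A\|_2^2+o(1)$. The third vanishes in case (B). In case (A) it tends to zero by Hölder's inequality for Schatten norms: the exponent conjugate to $p/2$ exceeds $2$, while $\|Q\|_2=O(1)$ and $\|Q\|\to0$.

For uniformity, note that the deterministic part of $\mathcal L$ has gradient $\frac12(M^{-2}-M^{-1})$, which is bounded in $\|\cdot\|_2$ on the sets considered. By (18), every term in (21) is therefore Lipschitz in $u$ with values in $L^4$, uniformly in $n$. Since $u\in\mathbb R^3$ and $4>3$, Kolmogorov's criterion gives stochastic equicontinuity. This proves (21). Local asymptotic normality follows, on taking $r=0$ in case (A).

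**Step 5: conclusion.** The covariance of $\Delta_n$ is $F_n$. Each $v^\top\Delta_n$ is a weighted sum of independent centred $\chi_1^2$ variables whose largest weight tends to zero. By Lindeberg's theorem, $F_n^{-1/2}\Delta_n\Rightarrow\mathcal N(0,I)$.

In (21), compare $\hat v$ with $F_n^{-1}\Delta_n$, keeping $r=\hat r$ in case (A). This gives
$$\hat v=F_n^{-1}\Delta_n+o_{\mathbb P}(1).$$
Now $v=D_n(\vartheta-\vartheta_0)$ for an invertible matrix $D_n$, and $\mathcal I_n=D_n^\top F_nD_n$. So $\mathcal I_n^{1/2}(\hat\vartheta-\vartheta_0)$ is a deterministic orthogonal transform of $F_n^{1/2}\hat v$. This proves normality.

In the likelihood ratio statistic, $\sup_r\mathcal L(\Sigma_r)$ cancels. Up to $o_{\mathbb P}(1)$, what remains is the squared length of a rank-one projection of $F_n^{-1/2}\Delta_n$. This gives the $\chi_1^2$ limit.

**Step 6: sharpness.** Let $d=1$ and $\nu_0=\frac12$. To the grid $\{1/n,2/n,\dots,1\}$, add the site $1/n+\varepsilon$, where $\varepsilon=e^{-\sqrt n}$.

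Use the local parameter $u$ of the grid alone. On the grid $h_j\asymp1/j$, so $S\lesssim n$, $\ell_n-\ell\lesssim1$ and $\Gamma\asymp\sqrt n$. Deleting a site cannot increase $H$. Hence (15) for the full design and (19) for the grid give $\hat u=O_{\mathbb P}(1)$.

Put $x=\sqrt n\,t$. The following estimates are uniform for bounded $u$.

- The increment $Y(1/n+\varepsilon)-Y(1/n)$ has variance $(c+o(1))\varepsilon^{2\nu}=(c+o(1))\varepsilon e^{2x}$ for some $c>0$.
- Its covariances with the grid values are $O(\varepsilon^{3/4})$, because $\int|\xi|^{3/4}f_\theta$ is bounded.
- The inverse covariance matrix of the grid has norm $n^{O(1)}$, by the bump estimate in Lemma 5.

Conditioning on the grid thus has a negligible effect on the increment. The extra site adds
$$-x-\tfrac12\zeta_0^2(e^{-2x}-1)+o_{\mathbb P}(1)$$
to (21), where $\zeta_0$ is standard normal and independent of the grid data.

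Maximise over $u_1$ and $r$. Along a subsequence, $\hat x$ converges in law to the maximiser $x_*$ of the strongly concave function
$$\sigma Gx-\tfrac12\sigma^2x^2-x-\tfrac12\zeta_0^2e^{-2x}.$$
Here $\sigma>0$, and $G$ is standard normal and independent of $\zeta_0$. With $x'=(\sigma G-1)/\sigma^2$, the first-order condition reads
$$x_*=x'+\sigma^{-2}\zeta_0^2e^{-2x_*}.$$
So $x_*>x'$ almost surely, and for every $\eta>0$ and $R\in\mathbb R$,
$$\mathbb P(x'>R)\le\mathbb P(x_*>R)\le\mathbb P(x'>R-\eta)+\mathbb P(\zeta_0^2>\sigma^2\eta e^{2R}).$$
If $x_*$ were normal, these bounds as $R\to\infty$ would force it to have the law of $x'$, contradicting $x_*>x'$. So $x_*$ is non-degenerate and not normal. By convergence of types, no deterministic normalisation makes $\hat\nu$ asymptotically standard normal. ∎

## 6. Proof of Theorem 3

Let $V'\supset V$ be the space of measures on $X_n\cup\{x_n^*\}$, with inner product $K_0$. Let $P$ be the orthogonal projection onto $V$. Define $M'_\theta$ and $B'_r$ on $V'$ by the same functions of $\xi$ as before.

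The true kriging error divided by $\sigma_{\theta_0}$ equals $Y(e_n)$ for a unit vector $e_n\perp V$. The kriging equations under $\theta$ give
$$\frac{m_\theta-m_{\theta_0}}{\sigma_{\theta_0}}=-Y(\mu_\theta),\qquad\frac{\sigma_\theta^2}{\sigma_{\theta_0}^2}=\langle M'_\theta(e_n+\mu_\theta),e_n+\mu_\theta\rangle,$$
where
$$\mu_\theta=-M_\theta^{-1}P(M'_\theta-I)e_n .$$

The operator-norm bounds in (18) hold on $V'$ by the same proof, with $y$ and $\Lambda$ taken from the enlarged design. For bounded $u$, it follows that $\mu_\theta$ is Lipschitz in $u$, uniformly in $n$, and that $\|M'_\theta-I-B'_r\|\to0$ uniformly.

We claim that $B'_re_n\to0$ uniformly for bounded $u$. In case (B), $\|B'_r\|\lesssim|r|\to0$.

In case (A), regard $e_n$ as an element of $H^{-s_0}(\mathbb R^d)$ with inner product $K_0$. It lies in the closed span of $\{\delta_x:x\in E\}$ and is orthogonal to $\delta_x$ for $x\in X_n$. The map $x\mapsto\delta_x$ is continuous and $X_n$ becomes dense in $E$, so $e_n\to0$ weakly. The supports lie in $E$, so Rellich's theorem gives $e_n\to0$ in $H^{-s_0-2}$. Since $B'_r$ is a compression of multiplication by a function that is $O(1/w)$,
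$$\|B'_re_n\|^2\lesssim E^{\theta_0}_{e_n}w^{-2}\to0 .$$

Thus $(M'_\theta-I)e_n\to0$, $\mu_\theta\to0$ and $\sigma_\theta/\sigma_{\theta_0}\to1$, all uniformly for bounded $u$. The Gaussian process $u\mapsto Y(\mu_\theta)$ has vanishing variance and uniformly Lipschitz increments in $L^4$. By Kolmogorov's criterion it tends to zero in probability, uniformly on bounded sets. Since $\hat u=O_{\mathbb P}(1)$, the theorem follows. ∎

## References

1. E. Anderes, On the consistent separation of scale and variance for Gaussian random fields, *Ann. Statist.* 38 (2010).
2. R. Bhatia, *Positive Definite Matrices*, Princeton University Press, 2007.
3. M. Sh. Birman and M. Z. Solomyak, Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$, *Mat. Sb.* 73 (1967).
4. D. Bolin and K. Kirchner, Equivalence of measures and asymptotically optimal linear prediction for Gaussian random fields with fractional-order covariance operators, *Bernoulli* 29 (2023).
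5. A. Brouste and M. Fukasawa, Local asymptotic normality property for fractional Gaussian noise under high-frequency observations, *Ann. Statist.* 46 (2018).
6. S. Castruccio, A general framework for identifiability and estimation of microergodic parameters: the Matérn model and beyond, arXiv:2612.10006.
7. I. A. Ibragimov and R. Z. Has'minskii, *Statistical Estimation: Asymptotic Theory*, Springer, 1981.
8. C. Kaufman and B. Shaby, The role of the range parameter for estimation and prediction in geostatistics, *Biometrika* 100 (2013).
9. M. Korte-Stapff, T. Karvonen and É. Moulines, Smoothness estimation for Whittle–Matérn processes on closed Riemannian manifolds, arXiv:2401.00510.
10. M. Kovács, A. Lang and A. Petersson, Hilbert–Schmidt regularity of symmetric integral operators on bounded domains with applications to SPDE approximations, arXiv, July 2021.
11. W.-L. Loh, S. Sun and J. Wen, On fixed-domain asymptotics, parameter estimation and isotropic Gaussian random fields with Matérn covariance functions, *Ann. Statist.* 49 (2021).
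12. F. Narcowich, J. Ward and H. Wendland, Sobolev error estimates and a Bernstein inequality for scattered data interpolation via radial basis functions, *Constr. Approx.* 24 (2006).
13. S. Petit, An asymptotic study of the joint maximum likelihood estimation of the regularity and the amplitude parameters of a periodized Matérn model, *Electron. J. Stat.* 19 (2025).
14. N. Pillai, Microergodicity implies orthogonality of Matérn fields on bounded domains in $\mathbb R^4$, arXiv:2603.23959.
15. E. Porcu, M. Bevilacqua, R. Schaback and C. Oates, The Matérn model: a journey through statistics, numerical analysis and machine learning, *Statist. Sci.* 39 (2024).
16. H. Putter and G. A. Young, On the effect of covariance function estimation on the accuracy of kriging predictors, *Bernoulli* 7 (2001).
17. A. Qaqish et al., Sharp asymptotic theory of maximum likelihood estimation for Gaussian processes with a Matérn kernel, preprint, 2026 (as cited in [6]).
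18. F. Schäfer, T. Sullivan and H. Owhadi, Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity, *Multiscale Model. Simul.* 19 (2021).
19. A. Simas and J. Wallin, Local asymptotic normality for spectral-tail likelihoods under fixed-domain sampling, arXiv:2610.09105.
20. M. L. Stein, *Interpolation of Spatial Data*, Springer, 1999.
21. D. Wang and W.-L. Loh, On fixed-domain asymptotics and covariance tapering in Gaussian random field models, *Electron. J. Stat.* 5 (2011).
22. H. Zhang, Inconsistent estimation and asymptotically equal interpolations in model-based geostatistics, *J. Amer. Statist. Assoc.* 99 (2004).
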